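\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\t{\tau}
\def\la{\lambda}
\def\e{\varepsilon}
\def\E{\mathbb E}
\def\N{\mathcal N}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\pf{\noindent{\bf Proof.}\quad}
\def\qed{\hfill$\Box$\medskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title{The Tracy--Widom $\beta$ distribution satisfies an algebraic differential equation if and only if $\beta$ is rational}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Selberg correlation integrals obey linear difference and differential systems whose size grows with the number of particles. For $\beta=1,2,4$ the largest eigenvalue also has a Painlev\'e description, which survives the soft edge limit. We determine the $\beta>0$ for which this limit has any description by an algebraic ordinary differential equation. For rational $\beta$ the Tracy--Widom distribution satisfies such an equation. For irrational $\beta$ it satisfies none, of any order. The second statement extends to the mean of every non-constant function, of polynomial growth, of the Airy$_\beta$ counting variable.
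\end{abstract}

\section{Introduction}
The Selberg density on $[0,1]^n$ is proportional to
\begin{equation}\label{sel}
\prod_{l=1}^n\la_l^{\alpha_1-1}(1-\la_l)^{\alpha_2-1}\prod_{j<l}|\la_j-\la_l|^{2\t},\qquad \t=\beta/2 .
\end{equation}
It is the eigenvalue density of the Jacobi $\beta$-ensemble \cite{Fo10}. Forrester and Ito \cite{FI} study the integrals of (\ref{sel}) against $\prod_l|x-\la_l|^\mu$ over $[0,x]^p\times[0,1]^{n-p}$. The case $p=n$, $\mu=0$ is the distribution function of the largest eigenvalue. These integrals have characterizations of two kinds. For every $\t$ they solve linear systems of size $n+1$, differential in $x$ \cite{Fo93,FR} and of difference type in $\mu$ \cite{FI}. For $\t=1$ they are also governed by the Painlev\'e VI equation \cite{FW}, in which $n$ is only a parameter.

Only an equation of the second kind remains finite as $n\to\infty$. At a soft edge the largest eigenvalue has the limiting distribution $F_\beta$, and Tracy and Widom \cite{TW} expressed $F_1,F_2,F_4$ through a Painlev\'e II transcendent. For general $\beta$, Ram\'\i rez, Rider and Vir\'ag \cite{RRV} characterized $F_\beta$ by a diffusion, and Bloemendal and Vir\'ag \cite{BV} by a partial differential equation. Rumanov \cite{Ru} attached Lax pairs to that equation for even $\beta$, and the case $\beta=6$ was developed in \cite{Ru,GIKM,IP}. In the bulk, too, finite differential systems are known for even $\beta$; see \cite{QV} for a recent account. It has been a standing question whether $F_\beta$ has a Painlev\'e-type description for general $\beta$. To our knowledge, no value of $\beta$ was known for which it has none.

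We settle the question, with ``Painlev\'e-type'' taken in its widest sense: $F_\beta$ satisfies an algebraic differential equation exactly when $\beta$ is rational. Solutions of such equations are closed under algebraic operations, differentiation, integration and composition. So for irrational $\beta$, no finite formula built by these operations from Painlev\'e, Garnier or Calogero--Painlev\'e transcendents can represent $F_\beta$.

The result is stated in Section 2. Section 3 treats irrational $\beta$. There $F_\beta$ is split exactly into terms in which $k$ eigenvalues have left the spectrum. The $k$-th term decays like $s^{-3\t k^2/2}e^{-4\t ks^{3/2}/3}$, and we show that exponents quadratic in $k$ are incompatible with a differential equation. The two analytic inputs are proved in the appendices. Section 4 treats rational $\beta$, using the monodromy of a Selberg correlation integral.

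Several ingredients come from earlier work. The splitting is a rigorous form of the eigenvalue instanton expansion of matrix models \cite{Da}. Its first term is the right tail studied in \cite{DV,BN}. The proof of Lemma \ref{local} adapts the method of Bourgade, Mody and Pain \cite{BMP}, and expansion by loop equations is as in \cite{BG}. The use of sparse exponents is in the spirit of the gap theorem of \cite{LR}. The contour calculus of Section 4 and its truncation at roots of unity go back to \cite{FeW}, and a related reduction of monodromy is used in \cite{ILT}.

\section{Definitions and main result}
Put $q=e^{2\pi i\t}$ and $\Delta(\la)=\prod_{j<l}|\la_j-\la_l|$. Let $\E_\nu$ denote the average with respect to the density $Z_\nu^{-1}\Delta(\la)^{2\t}\prod_{l=1}^\nu e^{-n\t\la_l^2/2}$ on $\mathbb R^\nu$. This is a limit of (\ref{sel}), and its normalization is Mehta's integral
\begin{equation}\label{mehta}
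Z_\nu=(2\pi)^{\nu/2}(n\t)^{-\nu/2-\t\nu(\nu-1)/2}\prod_{j=1}^\nu\frac{\Gamma(1+j\t)}{\Gamma(1+\t)} .
\end{equation}
Write $\N(x)=\#\{l:\la_l>x\}$ and $z(s)=2+sn^{-2/3}$. Let $N(s)$ be the number of points of the Airy$_\beta$ process above $s$, so that $F_\beta(s)=\mathbb P(N(s)=0)$. We use the following facts from \cite[Theorems 1.1--1.3]{RRV}.
\begin{itemize}
\item[(R1)] Under $\E_n$, $\N(z(s))$ converges in law to $N(s)$. (This holds at continuity points, and by Lemma \ref{an} every $s$ is one.)
\item[(R2)] $N(s)$ has the law of the number of explosions to $-\infty$, for $x\ge0$, of
\begin{equation}\label{ric}
dv=(s+x-v^2)\,dx+\sigma\,db(x),\qquad \sigma=2/\sqrt\beta .
\end{equation}
Here $b$ is a Brownian motion, and $v$ starts at $+\infty$ and restarts there after each explosion.
\item[(R3)] $F_\beta>0$, and $\log(1-F_\beta(s))\sim-\frac43\t s^{3/2}$ as $s\to\infty$.
\end{itemize}
By (R2) and the strong Markov property,
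\begin{equation}\label{geo}
\mathbb P(N(s)>j)\le(1-F_\beta(s))^{j+1}.
\end{equation}
For $\phi:\mathbb Z_{\ge0}\to\mathbb C$ of at most polynomial growth, put $H_\phi(s)=\E\,\phi(N(s))$. We will see that $H_\phi$ is real analytic. It is called \emph{differentially algebraic} if $P(s,H_\phi,H_\phi',\dots,H_\phi^{(r)})=0$ on some interval, and hence on $\mathbb R$, for a non-zero complex polynomial $P$.

\begin{thm}\label{main}
{\rm(a)} If $\beta$ is irrational and $\phi$ is not constant, then $H_\phi$ is not differentially algebraic.

{\rm(b)} If $\beta$ is rational and $\phi$ has finite support, then $H_\phi$ is differentially algebraic.

In particular $F_\beta$, and for each $j$ the distribution function of the $j$-th largest point, is differentially algebraic if and only if $\beta$ is rational.
\end{thm}

Part (a) also covers the one-point density and the thinned distributions $\E\,\zeta^{N(s)}$, where $|\zeta|\le1$ and $\zeta\ne1$. It further shows that the growth with $n$ of the systems in \cite{Fo93,FI} cannot be avoided by passing to non-linear differential equations.

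\begin{cor}\label{cor}
Let $\t$ be irrational. The integrals of {\rm(\ref{sel})} over $[0,x]^n$ do not satisfy algebraic differential equations in $x$ whose order and degree are bounded independently of $n,\alpha_1,\alpha_2$.
\end{cor}

As in \cite{FI}, the basic tool is integration by parts. Put $M(z)=\sum_l(z-\la_l)^{-1}$.

\begin{lem}\label{loop}
Let $\im z>0$, and let $O(\la)$ be smooth and symmetric, with derivatives of polynomial growth. Set
\[
\mathcal LO=\big(\t M^2+(\t-1)M'-n\t zM+n\nu\t\big)O+\sum_l\frac{1}{z-\la_l}\frac{\partial O}{\partial\la_l}.
\]
Then $\frac{d}{dx}\E_\nu[\phi(\N(x))O]=(z-x)\,\E_\nu[\phi(\N(x))\mathcal LO]$. In particular $\E_\nu\mathcal LO=0$.
\end{lem}
\pf Apply $\sum_l\partial_{\la_l}(z-\la_l)^{-1}$ to the integrand and integrate. The interaction contributes $\t\sum_{j\ne l}(z-\la_j)^{-1}(z-\la_l)^{-1}=\t(M^2+M')$. The jumps of $\phi(\N(x))$ at $\la_l=x$ give the derivative in $x$.\qed

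For $\im z\ge0$ let $R=\sqrt{z-2}\sqrt{z+2}$, $G=(z-R)/2$ and $X=M-nG$. Thus $G+1/G=z$, $|G|\le1$ and $G'=-G/R$. For $\nu=n-k$ we have
\begin{equation}\label{quad}
M^2-nzM+n\nu=X(X-nR)-nk .
\end{equation}
We also write $\xi(y)=n^{-2/3}X(z(y))$.

\section{Irrational $\beta$}
We state two analytic results and a combinatorial lemma, and deduce Theorem \ref{main}(a) from them. The two-constants theorem will be used in the following form. Suppose $h$ is holomorphic with $|h|\le A$ in a disc with real centre, and $|h|\le a\le A$ on the real diameter. Then $|h|\le a^{1-\vartheta}A^\vartheta$ on a smaller concentric disc. Here $\vartheta<1$ depends only on the ratio of the radii, and tends to $0$ with it.

\begin{lem}\label{an}
For all $\beta>0$ and $s_0\in\mathbb R$ there is $\delta\in(0,1)$ such that every $H_\phi$ extends to a bounded holomorphic function on $\{\re s>s_0,\ |\im s|<\delta\}$.
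\end{lem}
\pf See Appendix A.\qed

In the rest of this section $\t$ is irrational. Define
\[
\binom Nk_{\!q}=\prod_{j=0}^{k-1}\frac{1-q^{N-j}}{1-q^{j+1}},\qquad f_k(s)=\E\binom{N(s)}k_{\!q},\qquad t(s)=\tfrac43\t s^{3/2}.
\]
The $q$-binomial coefficient is a polynomial of degree $k$ in $q^N$, so it is bounded in $N$. It vanishes for $N<k$ and equals $1$ for $N=k$. Let $\Sigma=\{s:0\le\arg s\le3\pi/4\}$.

\begin{prop}\label{fk}
For $k\ge1$, $f_k$ continues holomorphically to the interior of $\Sigma$.

{\rm(a)} For every $\e>0$ we have $|e^{kt(s)}f_k(s)|\le C_{k,\e}\,e^{\e|s|^{3/2}}$ there.

{\rm(b)} In a sector about the ray $\arg s=\pi/4$ there is an asymptotic expansion
\[
f_k(s)\sim e^{-kt(s)}s^{-3\t k^2/2}\sum_{m\ge0}a_{k,m}s^{-3m/2},\qquad a_{k,0}\ne0 .
\]
\end{prop}
\pf See Appendix B.\qed

\begin{lem}\label{lac}
Let $k_1,\dots,k_d$ be positive integers with $k_i>2(k_{i+1}+\dots+k_d)^2$ for all $i$. No other multiset of positive integers has the same sum and the same sum of squares.
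\end{lem}
\pf Put $K'=k_2+\dots+k_d$, and let $m$ be the largest element of such a multiset. Then $m^2\le k_1^2+K'^2<(k_1+1)^2$. Also $m\ge k_1^2/(k_1+K')\ge k_1-K'$, so the remaining elements have sum at most $2K'$. Hence $m^2\ge k_1^2-4K'^2>(k_1-1)^2$. Thus $m=k_1$. Remove it and use induction.\qed

\noindent{\bf Proof of Theorem \ref{main}(a).}\quad
\underline{Step 1}: reductions. By triangularity there are unique $c_k$ with $\phi(N)=\sum_kc_k\binom Nk_q$. For $F_\beta$ they are $c_k=(-1)^kq^{k(k-1)/2}$. If only finitely many $c_k$ are non-zero, then $\phi$ is a non-constant polynomial in $q^N$. In that case $\bar\phi$ is not a polynomial in $q^N$, because the sequences $(q^{jN})_{N\ge0}$, $j\in\mathbb Z$, are linearly independent. Replacing $\phi$ by $\bar\phi$ if necessary, and subtracting a constant, we may assume that $c_0=0$ and that infinitely many $c_k$ are non-zero.

Suppose that $H=H_\phi$ is differentially algebraic. Then $\mathbb C(s,H,H',\dots)$ has finite transcendence degree over $\mathbb C$. So $P(H,H',\dots,H^{(r)})=0$ for some non-zero $P$ with constant coefficients. Substitute the formal sum $\sum_kc_kf_k$ into $P$. Let $Q_K$ be the finite sum of those terms $\prod_if_{k_i}^{(j_i)}$, with their coefficients, for which $\sum_ik_i=K$.

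\underline{Step 2}: every $Q_K$ vanishes identically. Take $\delta$ from Lemma \ref{an} with $s_0=0$, and put $s_1=2+i\delta/4$. By Proposition \ref{fk}(a) and Cauchy's estimate on discs of radius $\delta/8$,
\begin{equation}\label{sub}
|e^{kt}f_k^{(j)}|\le C_{k,j,\e}\,e^{\e|s|^{3/2}}\qquad\mbox{for }0\le\arg(s-s_1)\le2\pi/3 .
\end{equation}
The remainder $H-\sum_{k\le K'}c_kf_k$ is of the form $H_\psi$, where $\psi$ has polynomial growth and vanishes on $\{0,\dots,K'\}$. By (\ref{geo}) and (R3) it is $O(e^{-\t K's^{3/2}})$ for real $s\to\infty$. By Lemma \ref{an} and the two-constants theorem, it and its derivatives are $O(e^{-cK'|s|^{3/2}})$ on the ray $s_1+[0,\infty)$, with $c>0$ independent of $K'$.

Assume that $Q_0=\dots=Q_{K-1}=0$, and take $K'$ large. The equation $P=0$ and (\ref{sub}) then give $e^{Kt}Q_K=O(|e^{-t/2}|)$ on this ray. Hence
\[
h(u)=(e^{Kt}Q_K)(s_1+u^{2/3})
\]
is holomorphic for $\im u>0$ and continuous up to the real axis. It is $O(e^{\e|u|})$ for every $\e>0$, and it is $O(e^{-2c'u})$ as $u\to+\infty$ for some $c'>0$. So $e^{c'u}h(u)$ is of exponential type in the half plane and decays exponentially at both ends of the real axis. By the Phragm\'en--Lindel\"of principle, $e^{iAu}e^{c'u}h(u)$ is bounded for some $A>0$. A bounded holomorphic function $f$ on the half plane with $\int\log|f(u)|\,du/(1+u^2)=-\infty$ is zero \cite[Ch.~6]{Bo}. Therefore $Q_K=0$.

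\underline{Step 3}: contradiction. The expansions of Proposition \ref{fk}(b) can be differentiated. On $\arg s=\pi/4$, a term $\prod_if_{k_i}^{(j_i)}$ of $Q_K$ is asymptotic to $e^{-Kt}s^{-3\t L/2}$ times a Laurent series in $s^{-1/2}$, where $L=\sum_ik_i^2$. Since $\t$ is irrational, different values of $L$ give disjoint sets of exponents. So for each pair $(K,L)$, the expansions of the corresponding terms sum to zero.

Let $d\ge1$ be the degree of $P$. Among its monomials $\prod_{i=1}^dH^{(j_i)}$ of degree $d$, keep those for which $J=\sum j_i$ is largest. Replace each by $\sum_{\pi\in S_d}\prod_i\kappa_{\pi(i)}^{j_i}$, retaining its coefficient. This defines a polynomial $\widetilde P(\kappa_1,\dots,\kappa_d)$. It is non-zero, since different monomials give multiples of different monomial symmetric functions.

Choose $k_d,k_{d-1},\dots,k_1$ successively from the infinite set $\{k:c_k\ne0\}$, so that the hypothesis of Lemma \ref{lac} holds and $\widetilde P(k_1,\dots,k_d)\ne0$. Put $K=\sum k_i$ and $L=\sum k_i^2$. By the lemma, the only terms belonging to $(K,L)$ are those containing each of $f_{k_1},\dots,f_{k_d}$ exactly once. Their sum has leading term
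\[
e^{-Kt}s^{-3\t L/2}(-2\t\sqrt s)^J\,\widetilde P(k_1,\dots,k_d)\prod_ic_{k_i}a_{k_i,0}\ne0 .
\]
This is a contradiction.\qed

\section{Rational $\beta$}
Fix an integer $d\ge1$ with $q^d=1$ and $\phi(l)=0$ for $l\ge d$. Let $n\ge d$, $0<x<1$ and $1<\alpha_1,\alpha_2<2$. We integrate (\ref{sel}) against $\prod_l(z-\la_l)^{-\t}$, continuing the integrand analytically when points leave the real axis. Points placed on the same path are always ordered along it. For $\pm\im z>0$ and $0\le l<d$, define:
\begin{itemize}
\item $A_l^\pm(z)$, the integral with $l$ points on $(x,1)$ and $n-l$ on $(0,x)$;
\item $B_l^\pm(z)$, the integral with $l$ points on $(x,1)$, $n-l-1$ on $(0,x)$, and one on a simple loop round $z$, based at $x$ and lying in the half plane of $z$.
\end{itemize}
Let $V^\pm$ be the span of these $2d$ functions. It does not depend on the choice of branches.

\begin{lem}\label{mon}
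Continuation across any of the four intervals of $\mathbb R\setminus\{0,x,1\}$ maps $V^+$ onto $V^-$.
\end{lem}
\pf Exchanging two points by a half turn multiplies the integrand by $q^{\pm1}$. Put $[j]=1+q+\dots+q^{j-1}$. Up to phase factors, this gives two rules.

(i) Let $j$ points lie on a path and one more on a parallel copy. Merging the paths gives $j+1$ ordered points, with the factor $[j+1]$.

(ii) Let $j$ points lie on an arc from $x$ to $o$, where the integrand contains $(\la-o)^a$ with $a>-1$. Let one more run round a loop based at $x$ that encloses the arc. Collapsing the loop gives $j+1$ ordered points, with the factor $[j+1](1-q^je^{2\pi ia})$.

For $o=z$ we have $a=-\t$, and the factor in (ii) vanishes at $j=1$. So for $0<\t<1$, an integral with two or more points on nested loops round $z$, one on each, is zero. By (i), for irrational $\t$ this remains so when several points share a loop. These loop integrals are analytic in $\t>0$, so they vanish for all $\t$.

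When $z$ crosses $(x,1)$, it pushes that segment ahead of it. The pushed path is homotopic to a loop round $z$ followed by the segment. In $B_l^+$ this new loop encloses the old one. Since at most one point can lie on the loops, $A_l^+$ becomes a combination of $A_l^-$ and (for $l\ge1$) $B_{l-1}^-$, while $B_l^+$ becomes a multiple of $B_l^-$. Crossing $(0,x)$ is the same, with $B_l^-$ in place of $B_{l-1}^-$.

When $z$ crosses $(1,\infty)$, $A_l^+$ becomes a multiple of $A_l^-$. The loop in $B_l^+$ becomes $\ell\,\ell_z\,\ell^{-1}$, where $\ell$ encloses $(x,1]$ and $\ell_z$ is the loop defining $B_l^-$. The two passages along $\ell$ combine with the factor $1-q^{\pm1}$. By (ii), we obtain a multiple of $B_l^-$ plus a multiple of $(1-q^{l+1})A_{l+1}^-$. The latter vanishes for $l=d-1$. Similarly, crossing $(-\infty,0)$ takes $A_l^+$ and $B_l^+$ into the span of $A_l^-$ and $B_l^-$. The reverse inclusions follow by complex conjugation.\qed

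\begin{lem}\label{ode}
There is an integer $D$, depending only on $\t$ and $d$, with the following property. For all $n\ge d$ and $x\in\mathbb R$, the function
\[
\Psi(z;x)=\E_n\Big[\phi(\N(x))\prod_l(z-\la_l)^{-\t}\Big],\qquad\im z>0,
\]
is annihilated by a non-zero linear differential operator in $z$, of order at most $2d$, with polynomial coefficients of degree at most $D$.
\end{lem}
\pf We first work with (\ref{sel}). As $x\to0$, a suitable multiple of $A_l^+$ tends to $z^{-(n-l)\t}$ times an average of $\prod_{j\le l}(z-\la_j)^{-\t}$. The weight in this average contains $\prod_j\la_j^{2\t(n-l)}$, so the average has a finite non-zero limit as $z\to0$ along the imaginary axis. The limits for different $l$ are therefore linearly independent, and so are the $A_l^+$ for small $x$. For such $x$, extend them to a basis of $V^+$ using some of the $B_l^+$. Let $m\le2d$ be the dimension.

Choose the loop at distance at least $|\im z|/2$ from $z$, with length $O(1+|z|)$. If $\la_1$ is the point nearest to $z$, then $|\la_1-\la_j|\le2|z-\la_j|$ for all $j$. So all the factors $|z-\la_j|^{-\t}$ but one are absorbed by $\Delta^{2\t}$. Consequently
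\[
\begin{aligned}
|A_l^\pm|&\le C(1+|z|)^{-n\t}(1+|\im z|^{-\t}),\\
|B_l^\pm|&\le C(1+|z|)^{n\t+3}(1+|\im z|^{-\t}),
\end{aligned}
\]
where $C$ may depend on $n$.

Form the matrix of derivatives of orders $0,\dots,m$ of the basis, and let $W_i$ be the minor omitting order $i$. Then $\sum_i(-1)^iW_i\partial_z^i$ is a non-zero operator annihilating $V^+$. The basis has $d$ elements of type $A$ and at most $d$ of type $B$, so the powers $\pm n\t$ cancel. By Cauchy's estimate,
\[
|W_i|\le C(1+|z|)^{3d}(1+|\im z|^{-1})^b,\qquad b=\lceil2d(\t+2d)\rceil .
\]
By Lemma \ref{mon} the same bound holds after continuation to the lower half plane. Moreover, a circuit round $0$, $x$ or $1$ multiplies all the $W_i$ by a common non-zero constant.

Divide the $W_i$ by $z^{\kappa_0}(z-x)^{\kappa_1}(z-1)^{\kappa_2}$, with $0\le\re\kappa_j<1$, to make them single valued. Now average the subharmonic function $\log|W_i|$ over discs avoiding $0,x,1$. Since $\log|\im z|$ is locally integrable, the quotients have poles of order at most $b+1$ at these points, and are $O(|z|^{3d})$ at infinity. Clearing denominators gives polynomials of degree at most $D=3(b+1)+3d$.

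Thus for $f=\sum_l\phi(l)A_l^+$, with principal branches, the functions $z^j\partial_z^if$ ($i\le2d$, $j\le D$) are linearly dependent. This means that their Wronskian in $z$ vanishes. By analyticity it then vanishes for all $x\in(0,1)$ and all $\alpha_1,\alpha_2>1$. The dependence is preserved by affine changes of $z$ and by locally uniform limits. Put $\alpha_1=\alpha_2=\alpha$, replace $\la$ by $\frac12+\la\sqrt{n\t/8\alpha}$, rescale $x$ and $z$ likewise, and let $\alpha\to\infty$. After normalization, $f$ tends to $\Psi$.\qed

\begin{lem}\label{smooth}
For any $\beta>0$ and bounded $\phi$, the functions $H_n(s)=\E_n\phi(\N(z(s)))$ converge to $H_\phi$ locally uniformly, together with all derivatives.
\end{lem}
\pf Use Lemma \ref{loop} with $z=z(i)$. We have (\ref{quad}) and
\[
\sum_l(z-\la_l)^{-1}\partial_{\la_l}M^{(j)}=M^{(j+2)}/(j+2).
\]
So $n^{-4/3}\mathcal L$ maps a polynomial in $\xi(i),\xi'(i),\dots$ to another such polynomial, with coefficients bounded in $n$. By induction, $H_n^{(j)}(s)$ is the average of $\phi(\N(z(s)))$ times a fixed-degree polynomial in $s,\xi(i),\dots,\xi^{(2j)}(i)$ with bounded coefficients. By Lemma \ref{local} with $k=0$, it is locally bounded uniformly in $n$. Now use (R1) and the Arzel\`a--Ascoli theorem.\qed

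\noindent{\bf Proof of Theorem \ref{main}(b).}\quad
In a sector about the positive imaginary axis we have
\[
\Psi\sim\sum_{r\ge0}u_r(x)z^{-n\t-r},\qquad u_0(x)=\E_n\phi(\N(x)).
\]
This may be differentiated in $z$, and also in $x$, since $\partial_x\Psi$ is an integral of the same kind over the faces $\la_l=x$. Lemma \ref{loop} gives $\partial_x\Psi=(z-x)(\t^{-1}\partial_z^2+nz\partial_z+n^2\t)\Psi$. Comparing coefficients, with $u_{-1}=0$,
\[
nru_r=\t^{-1}(n\t+r-2)(n\t+r-1)u_{r-2}-\sum_{j=0}^{r-1}x^ju_{r-1-j}' .
\]
Hence
\begin{equation}\label{tri}
u_r=\frac{(-1)^r}{n^rr!}\,u_0^{(r)}+\sum_{i<r}p_{r,i}(x)\,u_0^{(i)},
\end{equation}
where the $p_{r,i}$ are polynomials of degree at most $r$.

Put $D'=D+2d$ and $\theta=-z\partial_z-n\t$. After multiplication by $z^{2d}$, the operator of Lemma \ref{ode} has the form $\sum c_{ij}z^j\theta^i$, with $0\le i\le2d$ and $0\le j\le D'$. So for each $x$ the $u_r$ satisfy a non-trivial difference equation,
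\[
\sum_{i,j}c_{ij}(r+j)^iu_{r+j}=0\qquad(r\ge0).
\]
Take the rows $r=(D'+1)m$ with $0\le m<(2d+1)(D'+1)$. Then
\begin{equation}\label{det}
\det\big[(r+j)^iu_{r+j}\big]_{r,(i,j)}=0 .
\end{equation}
As a polynomial in independent variables $u_r$, this determinant does not involve $n$, and it is non-zero. Indeed, different rows contain different variables. Split the rows into $D'+1$ consecutive blocks of size $2d+1$. In the rows of block $j$, set $u_{r+j}=1$ and the other variables equal to $0$. What remains is a product of Vandermonde determinants.

The substitution (\ref{tri}) is triangular and invertible. So (\ref{det}) is a non-trivial algebraic differential equation for $u_0$, with order and degree bounded independently of $n$. The same bounds hold for the resulting equation for $H_n(s)=u_0(z(s))$. Normalize its largest coefficient to have modulus one, and pass to a subsequence along which the coefficients converge. By Lemma \ref{smooth}, the limit is a non-trivial equation for $H_\phi$.\qed

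\noindent{\bf Proof of Corollary \ref{cor}.}\quad
As just seen, equations of bounded order and degree survive affine changes of variable and limits with all derivatives. In the limit $\alpha\to\infty$ used in Lemma \ref{ode}, the normalized integrals converge with all derivatives to the distribution function of the largest eigenvalue under $\E_n$. To see this, take the distances of the $\la_l$ from $x$ as integration variables and use dominated convergence. By Lemma \ref{smooth}, bounded equations would thus give an equation for $F_\beta$, contrary to Theorem \ref{main}(a).\qed

The equation obtained from (\ref{det}) is far from minimal. We have not determined the least order for a given rational $\beta$, and we make no claim about the Painlev\'e property. The corresponding dichotomy for gap probabilities in the bulk and at the hard edge is not treated here.

\appendix
\section{Appendix A -- Proof of Lemma \ref{an}}
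We first show that (\ref{ric}) explodes after time $L$ with probability at most $Ce^{-cL}$, uniformly in $s\ge s_0-1$. We may take $L$ large. Such an explosion requires one of two events.

\underline{Case 1}: $v$ stays in $(-\infty,0)$ throughout $[L/2,L]$. Start $v$ from any negative value at any time. Let $\tilde v$ have the same starting point and noise, with the drift increased by $4$. While both are negative, $\eta=\tilde v-v\ge0$ satisfies
\[
\eta'=4-(v+\tilde v)\eta\ge4+\eta^2,
\]
which forces blow-up within time $\pi/4$. So the events $E$ and $\tilde E$, that $v$ and $\tilde v$ respectively stay in $(-\infty,0)$ for unit time, are disjoint. The Cameron--Martin formula and the Cauchy--Schwarz inequality give
\[
\mathbb P(E)\le e^{8/\sigma^2}\mathbb P(\tilde E)^{1/2}\le e^{8/\sigma^2}(1-\mathbb P(E))^{1/2}.
\]
Thus $\mathbb P(E)\le1-c_0$, with $c_0>0$ depending only on $\beta$. By the Markov property, Case 1 has probability at most $(1-c_0)^{L/2-1}$.

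\underline{Case 2}: $v$ travels from $0$ to $-\infty$ after time $L/2$. Let $x_1\in[j,j+1]$ be its last zero before that explosion, and put $a=s+j$. Until $v$ reaches $-\sqrt{a/2}$, its drift is at least $a/2$. So for some $x_2>x_1$,
\[
\sigma(b(x_1)-b(x_2))\ge\sqrt{a/2}+\tfrac a2(x_2-x_1).
\]
This implies that either $\sigma|b-b(j)|$ reaches $\frac14\sqrt{a/2}$ on $[j,j+1]$, or
\[
\sup_{x\ge j+1}\big[\sigma(b(j+1)-b(x))-\tfrac a2(x-j-1)\big]\ge\tfrac12\sqrt{a/2}.
\]
Both have probability at most $Ce^{-ca}$. Summing over $j\ge L/2-1$ proves the claim.

Now let $N_L(s)$ count the explosions up to time $L$, and put $h_L(s)=\E\,\phi(N_L(s))$. By (\ref{geo}), $\E|\phi(N_L(s))|^2$ is bounded for $s\ge s_0-1$. The claim and the Cauchy--Schwarz inequality give $|h_L(s)-H_\phi(s)|\le C_\phi e^{-cL/2}$ for these $s$.

The variable $N_L(s)$ is a functional of the path $sx+\sigma b(x)$, $x\le L$. So the Cameron--Martin formula gives
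\[
h_L(s+u)=\E\big[\phi(N_L(s))\,e^{ub(L)/\sigma-u^2L/2\sigma^2}\big].
\]
Hence $h_L$ is entire, and $|h_L(s+iy)|\le C_\phi e^{y^2L/2\sigma^2}$. Apply the two-constants theorem to $h_{L+1}-h_L$ on the unit disc about any $s\ge s_0$. It gives $|h_{L+1}-h_L|\le C_\phi e^{-c'L}$ on the concentric disc of radius $\delta$, with $c'$ and $\delta$ independent of $s$ and $\phi$. Summing over $L$ completes the proof.\qed

\section{Appendix B -- Proof of Proposition \ref{fk}}
We work with $\E_{n-k}$, and constants never depend on $n$. Put
\[
g=\tfrac12G^2-\log G,\qquad \mathsf D(z)=e^{-ng(z)}\prod_l(z-\la_l),
\]
\[
p=2\t k,\qquad \gamma=\tfrac12k(p+\t-1).
\]
Then $g'=G$ and $\mathsf D'/\mathsf D=X$. Powers of $\mathsf D$ are defined by principal logarithms of the factors.

Let $S_\e=\{z:\e\le\arg(z-2)\le\pi-\e\}$ and $r=|z-2|$. In $S_\e$, with constants depending on $\e$,
\begin{equation}\label{geom}
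\begin{gathered}
\im z\asymp r,\qquad \im R\asymp|R|\asymp\sqrt{r(1+r)},\\
1-|G|^2\asymp|1-G^2|\asymp\min(\sqrt r,1).
\end{gathered}
\end{equation}
The last relations follow from $1-G^2=GR$ and $(1-|G|^2)/(1+|G|^2)=\im z/\im R$. Throughout the upper half plane, $|\im G|\le\min(1,|R|/2)$.

\subsection{Moment bounds}
\begin{lem}\label{local}
Let $k\ge0$ and $z,z_1,\dots,z_k\in S_\e$, with $\e\le|z_i-2|/r\le1/\e$. Let $\widetilde\E$ be the probability average obtained from $\E_{n-k}$ by inserting the weight $\varpi=\prod_i|\mathsf D(z_i)|^{2\t}$. Then $\widetilde\E|X(z)|^{2j}\le C_jr^{-2j}$ for every $j\ge1$. By Cauchy's formula, the same bound holds for $r^mX^{(m)}(z)$.
\end{lem}
\pf Put $Y=X(X-nR)$ and $B=n|R|+|X|$. Since $\im M<0$, the quantity $X-nR=M-n(z+R)/2$ has imaginary part at most $-n\im R/2$. Together with $|X-nR|\ge|X|-n|R|$, this gives $|Y|\ge cB|X|$. Also
\[
\sum_l|z-\la_l|^{-2}=|\im M|/\im z\le CB/r,\qquad n\le CB/r,
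\]
\[
|\partial_{\la_l}\log\varpi|\le C|z-\la_l|^{-1},\qquad |\partial_{\la_l}Y|\le2B|z-\la_l|^{-2}.
\]
Lemma \ref{loop} with $O=\varpi\bar Y|Y|^{2j-2}$, together with (\ref{quad}), now yields
\[
\widetilde\E|Y|^{2j}\le C\,\widetilde\E\big[|Y|^{2j-1}B/r+|Y|^{2j-2}B^2/r^2\big].
\]
By Young's inequality, $\widetilde\E[B^{2j}|X|^{2j}]\le Cr^{-2j}\,\widetilde\E B^{2j}$. As $B$ is an increasing function of $|X|$, the left side is at least $\widetilde\E B^{2j}\cdot\widetilde\E|X|^{2j}$.\qed

\begin{lem}\label{mom}
Let $\mathcal B_0=G^{kp}(1-G^2)^{-2\gamma}$. For $z\in S_\e$ with $nr^{3/2}\ge1$,
\[
\E_{n-k}|\mathsf D(z)|^p\asymp|\mathcal B_0|,\qquad \E_{n-k}\mathsf D(z)^p=\mathcal B_0\big(1+O(n^{-1}r^{-3/2})\big).
\]
\end{lem}
\pf Call the two averages $\mathcal A$ and $\mathcal B$. Take $z_1=\dots=z_k=z$ in Lemma \ref{local}, so that $\partial_z\log\mathcal A=\frac p2\widetilde\E X$. Lemma \ref{loop} with $O=|\mathsf D(z)|^p$ gives
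\[
\t R\,\widetilde\E X=-\t k+\Big(\t-1+\frac p2\Big)G'+\frac p2\,\frac{G-\bar G}{z-\bar z}+O\Big(\frac1{nr^2}\Big).
\]
Without the error term, this is the equation satisfied by
\[
\mathcal A_0=|G|^{kp}\,|1-G^2|^{-k(\t-1+p/2)}(1-|G|^2)^{-kp/2}.
\]
To check this, use $(\log G)'=-1/R$, $(\log(1-G^2))'=-2G'/R$ and
\[
\partial_z\log(1-|G|^2)=-\frac{G-\bar G}{R(z-\bar z)} .
\]
So the gradient of $\log(\mathcal A/\mathcal A_0)$ is $O(1/(n|R|r^2))$. Its integral along the ray from $z$ to infinity is $O(n^{-1}r^{-3/2})$, and $\mathcal A/\mathcal A_0\to1$ at infinity. Since $\mathcal A_0\asymp|\mathcal B_0|$ by (\ref{geom}), the first claim follows.

With $O=\mathsf D(z)^p$ we find in the same way
\[
\t R\,\mathcal B'=p\big(-\t k+(\t-1+p)G'\big)\mathcal B+O\big(\mathcal A/(nr^2)\big).
\]
The homogeneous equation is solved by $\mathcal B_0$. Hence $(\mathcal B/\mathcal B_0)'=O(1/(n|R|r^2))$, and we integrate from infinity as before.\qed

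Define, for $x_1,\dots,x_k\in\Sigma$,
\[
w_n(x_1,\dots,x_k)=n^{-2\gamma/3}\,\E_{n-k}\prod_i\mathsf D(z(x_i))^{2\t}.
\]
For $x\in\Sigma$ let $x'=x+i(\e|x|+1)$. Each $|z-\la_l|$ increases with $\im z$, and $|\im G|\le C|z-2|^{1/2}$. Therefore
\[
|\mathsf D(z(x))|\le|\mathsf D(z(x'))|\exp\big(C\e|x|^{3/2}+C(1+|x|)^{1/2}\big),
\]
with $C$ independent of $\e\le1$. Lemma \ref{mom} applies at $z(x')$ and gives $n^{-2\gamma/3}\E_{n-k}|\mathsf D(z(x'))|^p\le C_\e|x'|^{|\gamma|}$. By H\"older's inequality, after renaming $\e$,
\begin{equation}\label{wb}
|w_n(x)|\le C_\e\exp\Big(\e\sum_i|x_i|^{3/2}\Big)\qquad\mbox{on }\Sigma^k,\mbox{ for every }\e>0 .
\end{equation}
By Montel's theorem, we may pass to a subsequence along which $w_n$ converges in the interior of $\Sigma^k$ to a holomorphic function $w$. By Lemma \ref{mom}, in closed subsectors,
\begin{equation}\label{diag}
w(x,\dots,x)=(4x)^{-\gamma}\big(1+O(|x|^{-3/2})\big).
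\end{equation}

\subsection{Proof of part (a)}
Choose $k$ of the $N$ eigenvalues lying above a given level. Give the choice the weight $q^m$, where $m$ counts the pairs consisting of a chosen eigenvalue and a larger unchosen one. These weights sum to $\binom Nk_q$. For real $x$, the boundary value $(x-\la+i0)^{2\t}$ equals $q|x-\la|^{2\t}$ if $\la>x$, and $|x-\la|^{2\t}$ otherwise. So the weights are reproduced by taking boundary values in the interaction between chosen and unchosen eigenvalues.

Put $\Phi=z^2/2-2g-1$, so that $\Phi'=R$ and $\Phi(2)=0$. Integrating out the unchosen eigenvalues gives, for $s\ge0$,
\begin{equation}\label{exact}
\E_n\binom{\N(z(s))}k_{\!q}=\kappa_n\int\Delta(u)^{2\t}w_n(s+u)\prod_ie^{-n\t\Phi(z(s+u_i))}\,du .
\end{equation}
The integral is over $0<u_1<\dots<u_k$, and $s+u=(s+u_1,\dots,s+u_k)$. By (\ref{mehta}) and Stirling's formula,
\[
\kappa_n=\frac{n!}{(n-k)!}\frac{Z_{n-k}}{Z_n}\,e^{-nk\t}n^{\frac23(\gamma-k-\t k(k-1))}\longrightarrow\kappa=\Big(\frac{\Gamma(1+\t)}{2\pi\t^\t}\Big)^k .
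\]
We have $n\t\Phi(z(x))\to t(x)$ locally uniformly. For $\re x\ge\im x\ge0$ we also have $\frac{d}{d\re x}\,n\re\Phi(z(x))=n^{1/3}\re R\ge|x|^{1/2}$. With (\ref{wb}), this shows that the right side of (\ref{exact}) is continuous on $\Sigma$, holomorphic inside, and locally bounded uniformly in large $n$. In the interior it converges to
\begin{equation}\label{lim}
\kappa\int\Delta(u)^{2\t}w(s+u)\prod_ie^{-t(s+u_i)}\,du .
\end{equation}
On the positive axis it converges to $f_k$, by (R1). By Lemma \ref{an}, $f_k$ is holomorphic near that axis. Consider the difference between the right side of (\ref{exact}) and $f_k$ on a small half disc. It is uniformly bounded and tends to zero pointwise on the diameter. By subharmonicity of its logarithm and Fatou's lemma, it tends to zero inside. Thus (\ref{lim}) is the continuation of $f_k$.

Finally, $\re\sqrt x\ge c|x|^{1/2}$ in $\Sigma$, so
\begin{equation}\label{gain}
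\re t(s+u)\ge\re t(s)+cu^{3/2}\qquad(s\in\Sigma,\ u\ge0).
\end{equation}
Part (a) follows from (\ref{wb}), (\ref{lim}) and (\ref{gain}).\qed

\subsection{Proof of part (b)}
Let $U=\{x:\pi/8<\arg x<3\pi/8\}$. For $x_i,y_l\in U$ and large $\rho$, put
\[
T_j(y_1,\dots,y_j)=\lim n^{-2\gamma/3}\,\E_{n-k}\Big[\prod_{i=1}^k\mathsf D(z(\rho x_i))^{2\t}\prod_{l=1}^j\rho\,\xi(\rho y_l)\Big],
\]
so that $T_0=w(\rho x)$. By Lemmas \ref{local} and \ref{mom} and Montel's theorem, these limits exist along a further subsequence and are holomorphic. The same lemmas give, for every $j$,
\begin{equation}\label{apr}
T_j=O(\rho^{-\gamma})\qquad\mbox{locally uniformly in the $x_i$ and $y_l$.}
\end{equation}
Apply Lemma \ref{loop} at the point $z(\rho y)$ to the expression in brackets, and let $n\to\infty$. Write ${\bf y}=(y_1,\dots,y_j)$, and ${\bf y}_l$ for ${\bf y}$ with $y_l$ omitted. We obtain
\begin{equation}\label{hier}
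\begin{split}
2\t\sqrt y\,T_{j+1}(y,{\bf y})={}&a(y)T_j({\bf y})-\sum_l\partial_{y_l}\Big(\frac1{\sqrt y+\sqrt{y_l}}\Big)T_{j-1}({\bf y}_l)\\
&+\rho^{-3/2}\mathcal M_j,
\end{split}
\end{equation}
where
\begin{align*}
a(y)={}&-\frac{\t-1}{2\sqrt y}-\sum_i\frac{2\t}{\sqrt y+\sqrt{x_i}},\\
\mathcal M_j={}&\t T_{j+2}(y,y,{\bf y})+(\t-1)\partial_yT_{j+1}(y,{\bf y})\\
&+2\t\sum_i\frac{T_{j+1}(y,{\bf y})-T_{j+1}(x_i,{\bf y})}{y-x_i}
+\sum_l\partial_{y_l}\frac{T_j(y,{\bf y}_l)-T_j(y_l,{\bf y}_l)}{y-y_l}.
\end{align*}
The operations in $\mathcal M_j$ act only on the $y$ variables, and they preserve locally uniform bounds on holomorphic functions.

We claim that for all $m$ and $j$,
\[
T_j=C_{j,m}T_0+O(\rho^{-\gamma-3m/2}),
\]
where $C_{j,m}$ is a polynomial in $\rho^{-3/2}$ with coefficients holomorphic in $x$ and ${\bf y}$. For $m=0$ this is (\ref{apr}). If it holds for $m$ and all $j$, insert it into $\mathcal M_j$. Then (\ref{hier}) gives it for $m+1$, by induction on $j$.

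Now $\rho\,\partial_\rho T_0=2\t\sum_ix_iT_1(x_i)$ and $\sum_i\sqrt{x_i}\,a(x_i)=-\gamma$. So the bounded function $\rho^\gamma T_0$ satisfies
\[
\rho\,\partial_\rho(\rho^\gamma T_0)=\big(b_1\rho^{-3/2}+\dots+b_{m-1}\rho^{-3(m-1)/2}\big)\rho^\gamma T_0+O(\rho^{-3m/2})
\]
for every $m$, with $b_i$ holomorphic in $x$. Integrating, we get
\[
w(\rho x)\sim\sum_{m\ge0}\rho^{-\gamma-3m/2}\,\omega_m(x),
\]
locally uniformly on $U^k$. By uniqueness of the expansion, the holomorphic function $\omega_m$ is homogeneous of degree $-\gamma-3m/2$. By (\ref{diag}), $\omega_0(x,\dots,x)=(4x)^{-\gamma}$.

It remains to apply Watson's lemma to (\ref{lim}), with $\arg s$ near $\pi/4$. Fix a small $\eta>0$. By (\ref{wb}) with $\e$ small, and (\ref{gain}), the region $u_k>\eta|s|$ contributes $O(|e^{-kt(s)}|e^{-c|s|^{3/2}})$. In the remaining region we insert the expansion of $w$. There $\re(t(s+u_i)-t(s))\ge cu_i|s|^{1/2}$, and $t(s+u_i)-t(s)=2\t\sqrt s\,u_i+\cdots$. So $u_i$ is of order $|s|^{-1/2}$, and Taylor expansion in $u_i/s$ produces a series in $s^{-3/2}$. The leading power of $s$ is
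\[
-\gamma-\tfrac12\big(k+\t k(k-1)\big)=-\tfrac32\t k^2,
\]
and its coefficient is the Laguerre--Selberg integral
\[
a_{k,0}=\kappa\,4^{-\gamma}\int_{0<u_1<\dots<u_k}\Delta(u)^{2\t}e^{-2\t(u_1+\dots+u_k)}\,du>0 .
\]
This proves part (b).\qed

As a check, $k=1$ gives $a_{1,0}=\Gamma(\beta/2)/(2\pi(4\beta)^{\beta/2})$ and the power $s^{-3\beta/4}$, in agreement with the right tail in \cite{DV,BN}.

\end{document}
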